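\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Si}{\Sigma}
\newcommand{\tSi}{\widetilde\Sigma}
\newcommand{\hSi}{\widehat\Sigma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\dd}{\mathbf d}
\newcommand{\UU}{\mathcal U}
\newcommand{\WW}{\mathcal W}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Loj}{{\L}ojasiewicz }

\title{There is no energy threshold for the Willmore flow of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

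\begin{document}

\begin{abstract}
Using a \Loj inequality which is uniform for symmetric surfaces close to a Lawson surface modulo degenerating M\"obius transformations, we show that the Willmore flow of embedded tori can become singular in finite time at energies arbitrarily close to the minimum $2\pi^2$, and that the $8\pi$ convergence theorem of Kuwert and Sch\"atzle fails in every positive genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_t$, $t\in[0,T)$, be a maximal smooth family of immersions of a closed surface into $\R^3$, with images $\Si_t$, which moves by the gradient flow of the Willmore energy
$$W(\Si):=\int_\Si H^2\,d\mu,$$
that is, by the Willmore flow
$$\partial_t f=-G\nu,\qquad G:=\Delta H+|A^\circ|^2H .$$
Here $\nu$ is the unit normal, $A_{ij}=\langle\partial_i\partial_jf,\nu\rangle$ and $H=\frac12\operatorname{tr}A$, so round spheres have energy $4\pi$. Kuwert and Sch\"atzle \cite{KS1,KS2,KS3} proved that $T$ can be finite only if curvature concentrates, and that every sphere of energy at most $8\pi$ flows for all time and converges to a round sphere. Blatt \cite{Blatt} showed that this constant is optimal.

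It is natural to ask whether energy below $8\pi$ also guarantees global existence and convergence in positive genus. Dall'Acqua, M\"uller, Sch\"atzle and Spener \cite{DMSS} proved that it does for tori of revolution, and they give several reasons why $8\pi$ could be the threshold in every genus. In particular, surfaces below this level are embedded \cite{LY}. Further evidence comes from the theorem of Chill, Fa\v{s}angov\'a and Sch\"atzle \cite{CFS} that the flow converges if it starts close enough to a local minimiser in a strong norm. By the work of Marques and Neves \cite{MN}, this applies to each M\"obius image of the Clifford torus; see also \cite{MoN}. The singular solutions found in \cite{Blatt,DMSS,MBS} all start above $8\pi$, and those papers do not decide whether the singularity forms in finite or in infinite time.

We show that the answer is negative in every positive genus, and that for tori no bound above the minimal energy is sufficient. Let $\xi_{g,1}\subset S^3$ be Lawson's minimal surface of genus $g$ \cite{Lawson}, and let $W_g$ be its area, which is also the Willmore energy of its compact stereographic images. Thus $\xi_{1,1}$ is the Clifford torus, $W_1=2\pi^2$, and $W_g<8\pi$ for all $g$ by \cite{Kusner}.

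\begin{thm}\label{thm:main}
Let $g\ge1$ and $0<\eps<8\pi-W_g$. There is a smooth closed embedded surface $\Si_0\subset\R^3$ of genus $g$ with
$$W(\Si_0)<W_g+\eps$$
whose Willmore flow has finite maximal existence time $T$.

The surfaces $\Si_t$ are embedded and stay within Hausdorff distance $\eps$ of a fixed unit sphere. There are times $t_k\nearrow T$, points $x_k$ and scales $\la_k\to0$ such that $\la_k^{-1}(\Si_{t_k}-x_k)$ converges in $C^2_{loc}$ to a surface which is, up to a similarity, the stereographic projection of $\xi_{g,1}$ from one of its own points.
\end{thm}

Let us describe the mechanism. The energy is M\"obius invariant, but the flow is not. If a Lawson surface is inverted about a point very close to it, the result is a critical point which looks like a round sphere with $g$ handles of size $\la\ll1$. Our solutions follow this family of critical points and reach $\la=0$ in finite time. We detect this by means of the quantity
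\begin{equation}\label{def:I}
I(\Si):=\int_{\Omega_\Si}\psi\,dx,\qquad \psi(x):=\frac{x_1^2-x_2^2}{|x|^2},
\end{equation}
where $\Omega_\Si$ is the region enclosed by $\Si$ and the handles lie near the origin. In the presence of two reflection symmetries, $I$ is nonnegative on the critical points which the flow can reach, and it is almost conserved. A solution starting with $I$ sufficiently negative can therefore never slow down, although it has only a finite amount of energy to spend. We make no claim about perturbations which break the symmetries.

The main tool is a \Loj inequality, Theorem \ref{thm:loj}, whose constant stays bounded as $\la\to0$. The idea for it comes from the work of Rupflin, Waldron and Woodward \cite{RWW} on harmonic map flow. They treat a single concentrated bubble by undoing the concentration with a conformal map, applying a gradient inequality in a dual Sobolev norm at one fixed critical point, and comparing this norm with the $L^2$ norm of the original gradient. In \S\ref{sec:loj} we do the same with the M\"obius group of $\R^3$, and we add a weighted version of the estimate which gains a power of $\la$. This gain yields the almost conservation of $I$ in \S\ref{sec:main}.

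Two other ingredients have precedents. Testing the gradient with the variation of the bubble scale is a basic step in the work of Malchiodi, Rupflin and Sharp \cite{MRS}. The function $\psi$ describes the leading effect of the handles on the sphere, and such terms appear in Bauer and Kuwert \cite{BK} and in Ikoma, Malchiodi and Mondino \cite{IMM}.

\section{Estimates near the Lawson surface}\label{sec:model}

Unless stated otherwise, surfaces are smooth, closed, connected and embedded in $\R^3$, and $\nu$ is the outer normal. We write $y=(y',y_3)$ for points of $\R^3$, $\ell$ for the third coordinate axis, $\iota(x)=x/|x|^2$ for the inversion, and
$$\de(\Si):=\norm{G}_{L^2(\Si)}.$$
Along the flow we have $\frac d{dt}W=-\de^2$.

Simon's monotonicity formula \cite[\S1]{Simon} gives universal constants $c,C>0$ with
\begin{equation}\label{est:area}
|\Si\cap B_R(x)|\le CW(\Si)R^2,\qquad R^{-2}|\Si\cap B_R(x)|+\int_{\Si\cap B_R(x)}H^2\ge c,
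\end{equation}
the second estimate for $x\in\Si$. It also gives the Li--Yau inequality for compactly supported integral varifolds with mean curvature in $L^2$: the density exists and is at most $W/4\pi$ at every point \cite[Appendix]{KS3}. In particular, a flow with energy below $8\pi$ stays embedded. We will further use the following results.

\begin{prop}[Kuwert--Sch\"atzle]\label{prop:KS}
There are universal constants $\eps_0,c_0,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] \cite[Theorem 2.10]{KS1} If $x\in\Si$ and $\int_{\Si\cap B_R(x)}|A|^2\le\eps_0$, then
$$|A(x)|^2\le C\norm A\,(\norm G+R^{-2}\norm A),$$
where the norms are those of $L^2(\Si\cap B_R(x))$.
\item[(ii)] \cite[Theorem 1.2]{KS2}, \cite[Theorem 3.5]{KS1} If $\int_{\Si_0\cap B_R(x)}|A|^2\le\eps'\le\eps_0$ for all $x$, then $T>c_0R^4$, and $|A|\le C\sqrt{\eps'}/R$ at time $c_0R^4$.
\item[(iii)] \cite[Lemmas 3.1 and 4.1]{KS3} Let $\hSi\subset\R^3$ be a noncompact properly embedded surface with $0\notin\hSi$, $G=0$, $\int|A|^2<\infty$ and $\lim_{R\to\infty}|\hSi\cap B_R|/(\pi R^2)<2$. Then $\iota(\hSi)\cup\{0\}$ is a smooth closed surface with $G=0$.
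\end{enumerate}
\end{prop}

We compare surfaces using the distance
$$\dd(\Si,\Si'):=\sup\Big\{\Big|\int_\Si\chi-\int_{\Si'}\chi\Big|:\ \chi\in C^1(\R^3),\ |\chi|+|\na\chi|\le1\Big\}.$$
Along the flow we have $\frac d{dt}\int_{\Si_t}\chi=\int_{\Si_t}(2H\chi-\partial_\nu\chi)G$. Using this first with $\chi=1$ to bound the area, we get
\begin{equation}\label{est:d-flow}
\dd(\Si_0,\Si_t)\le C\int_0^t\de,
\end{equation}
where $C$ depends only on upper bounds for $W(\Si_0)$, $|\Si_0|$ and $\int_0^t\de$.

\begin{lemma}\label{lem:conv}
Let $\Si_k$ and $M$ be surfaces with $W(\Si_k)\le8\pi$ and $\dd(\Si_k,M)\to0$.
\begin{enumerate}
\item[(a)] $\Si_k\to M$ in the Hausdorff distance.
\item[(b)] Suppose that the curvatures of $\Si_k$ are uniformly bounded in an open set $U$. Then, on compact subsets of $U$, the surface $\Si_k$ is eventually a single normal graph over $M$, and it converges to $M$ in $C^1$. If also $\norm G_{L^2(\Si_k\cap U)}$ is bounded, it converges in $C^2$.
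\item[(c)] Suppose that $\limsup\int_{\Si_k}|A|^2\le\int_M|A|^2$. Then for each $R>0$ we have $\sup_x\int_{\Si_k\cap B_R(x)}|A|^2\le C_MR^2$ for all large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every point of $M$ is a limit of points of $\Si_k$. Suppose that infinitely many $\Si_k$ contain a point at distance $s>0$ from $M$. By connectedness, for any $n$ we find $n$ disjoint balls of radius $s/8n$ which are centred on $\Si_k$ and lie at distance at least $s/4$ from $M$. The area of $\Si_k$ in these balls tends to zero. By \eqref{est:area} each ball eventually carries energy at least $c/2$, which is impossible for large $n$.

(b) Locally, $\Si_k$ is a union of graphs of a fixed size which are bounded in $C^2$. By (a) each of them converges to $M$ in $C^1$, and by the convergence of area there is only one. If $G$ is bounded in $L^2$, then so is $\Delta H$. The metrics are uniformly Lipschitz in graph coordinates, so $H$ is locally bounded in $W^{2,2}\subset C^{0,1/2}$. Schauder estimates then bound the graphs in $C^{2,1/2}$.

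(c) Any varifold limit of $\Si_k$ is integral and has the same weight measure as $M$, so it equals $M$. Under this convergence $\int|A|^2$ is lower semicontinuous on open sets \cite{Hutchinson}. If $x_k\to x$, we apply this to the complement of $\overline B_{2R}(x)$ and get $\limsup\int_{\Si_k\cap B_R(x_k)}|A|^2\le\int_{M\cap\overline B_{2R}(x)}|A|^2$.
\end{proof}

We now fix $g\ge1$ and write $\xi=\xi_{g,1}$. We recall from \cite{Lawson,KW} that, in suitable coordinates $u_1,\dots,u_4$ on $\R^4$, the surface $\xi$ is invariant under $u_1\mapsto-u_1$, under $u_2\mapsto-u_2$, and under the rotation by $2\pi/(g+1)$ of the $(u_3,u_4)$-plane. It meets the great circle $\Gamma=\{u_1=u_2=0\}$ orthogonally in $2g+2$ equally spaced points, and it meets $\Gamma^\perp=\{u_3=u_4=0\}$ orthogonally in four points.

The stability statement in the next lemma is due to Weiner \cite{Weiner} for $g=1$ and to Kusner and Wang \cite{KuW} for $g\ge2$. For completeness we derive it from the index theorem of Kapouleas and Wiygul.

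\begin{lemma}\label{lem:lawson}
No point of $\xi\cap\Gamma$ is umbilic. The second variation of the Willmore energy at $\xi$ is nonnegative, and its kernel consists of the normal components of conformal Killing fields.
\end{lemma}

\begin{proof}
Let $J=\Delta+|A|^2+2$ be the Jacobi operator of $\xi\subset S^3$. In $S^3$ the energy is $\int(1+H^2)$, and its second variation at $\xi$ is $\frac12\int\phi\,J(J-2)\phi$. The four components of $\nu$ are the normal components of the conformal gradient fields. They are linearly independent and satisfy $J\nu_i=2\nu_i$. For $g=1$ the lemma follows by Fourier series, so let $g\ge2$.

By \cite[Theorem 6.21]{KW}, the operator $J$ has exactly $2g+3$ positive eigenvalues, and its kernel is generated by Killing fields. For the stability statement it is therefore enough to find $2g-1$ eigenvalues larger than $2$.

The rotational symmetry forces the Hopf differential to vanish to order at least $g-1$ at the four points of $\xi\cap\Gamma^\perp$. It has $4g-4$ zeros in total, so there are no other umbilic points.

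Now let $p\in\xi\cap\Gamma$ and $v=\nu\cdot p$, so that $dv=-A(p^\top,\cdot)$. The function $v$ vanishes to order at least $2$ at $\pm p$, and to order at least $g$ on $\xi\cap\Gamma^\perp$. Its nodal set is a finite graph in which $2k$ edges meet at a zero of order $k$ \cite{Cheng}. By Euler's formula, $v$ has at least
$$(2-2g)+2+4(g-1)=2g$$
nodal domains. Courant's nodal domain theorem gives the required eigenvalues.
\end{proof}

Let $L\subset\R^3$ be the stereographic image of $\xi$ from a point of $\Gamma\setminus\xi$, with $\Gamma$ mapped to $\ell$. It is invariant under the reflections $y_1\mapsto-y_1$ and $y_2\mapsto-y_2$. The words \emph{symmetric}, \emph{even} and \emph{equivariant} will always refer to these two reflections.

After a translation along $\ell$, and possibly after reversing $y_3$ and exchanging $y_1$ with $y_2$, we have $0\in L$ and $\nu(0)=e_3$, and near the origin
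\begin{equation}\label{eq:h}
\Omega_L=\{y_3<h(y')\},\qquad h(y')=\tfrac12(\kappa_1y_1^2+\kappa_2y_2^2)+O(|y'|^4),\qquad\kappa_1>\kappa_2.
\end{equation}
Here $h$ is an analytic function of $y_1^2$ and $y_2^2$. We fix three distinct points $p_0=0$, $p_1$, $p_2$ of $L\cap\ell$ and set $r(y)=|y|$ on $L$. From now on, the constants implicit in $\lesssim$ and $\sim$ depend only on $L$ and these points.

For $w$ small in $C^1(L)$, let $L_w=\{y+w(y)\nu(y):y\in L\}$ and $\WW(w)=W(L_w)$. Let $Q=d^2\WW(0)$. By conformal invariance, Lemma \ref{lem:lawson} applies to $Q$. Averaging over the reflections shows that the even elements of $\ker Q$ are the normal components of the linear combinations of
\begin{equation}\label{eq:fields}
e_3,\qquad y,\qquad K(y)=2y_3y-|y|^2e_3 .
\end{equation}
On $\ell$, such a combination is $e_3$ times a polynomial of degree at most two. Hence
\begin{equation}\label{eq:Y}
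\text{an even element of $\ker Q$ which vanishes at $p_0,p_1,p_2$ is zero.}
\end{equation}
Let $\YY$ be the space of smooth even functions on $L$ which vanish at $p_0,p_1,p_2$. The form $Q$ is elliptic and nonnegative, so it controls the $H^2$ distance to its kernel. Since $H^2(L)\subset C^0(L)$, \eqref{eq:Y} gives
\begin{equation}\label{est:coercive}
Q(w,w)\gtrsim\norm w_{H^2}^2\qquad\text{for }w\in\YY.
\end{equation}

The integrand of $\WW$ is a polynomial of degree two in $\na^2w$, with coefficients depending smoothly on $(y,w,\na w)$. Write $[w]_1=|w|+|\na w|$ and $[w]_2=[w]_1+|\na^2w|$. As $d\WW(0)=0$, Taylor's theorem gives
\begin{equation}\label{est:taylor}
|d\WW(w)\phi-Q(w,\phi)|\lesssim\int_L[w]_1[w]_2[\phi]_2+[w]_2^2[\phi]_1 .
\end{equation}
Combining this with \eqref{est:coercive} and integrating along the segment from $0$ to $w$, we obtain
\begin{equation}\label{est:local}
d\WW(w)w\sim\norm w_{H^2}^2\sim\WW(w)-W_g\qquad\text{for $w\in\YY$ with $\norm w_{C^1}$ small.}
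\end{equation}

We also need a minimising property of $L$ among surfaces which are not known to be graphs.

\begin{lemma}\label{lem:well}
There is $\eta_*>0$ such that the following holds for symmetric surfaces $M$ with
\begin{equation}\label{ass:well}
p_0,p_1,p_2\in M,\quad W(M)<8\pi,\quad\dd(M,L)\le\eta_*,\quad\int_M|A|^2\le\int_L|A|^2+4\eta_* .
\end{equation}
We have $W(M)\ge W_g$. If $G=0$ on $M$, then $M=L$. If $M_k$ are such surfaces and $W(M_k)\to W_g$, then $\dd(M_k,L)\to0$.
\end{lemma}

\begin{proof}
Let $M(t)$ be the flow of $M$, which is symmetric by uniqueness. We claim that for any $\theta>0$, if $\eta_*$ is small enough, there is $t\le1$ such that $M(t)=L_v$ with $\norm v_{C^1}\le\theta$.

Indeed, suppose that $M_k$ satisfy \eqref{ass:well} with constants $\eta_*$ tending to zero. By Lemma \ref{lem:conv}(c) there are $R_k\to0$ with $\sup_x\int_{M_k\cap B_{R_k}(x)}|A|^2\lesssim R_k^2$. By Proposition \ref{prop:KS}(ii), the surfaces $M_k(t_k)$ with $t_k=c_0R_k^4$ have uniformly bounded curvature. Since $\int_0^{t_k}\de\le\sqrt{8\pi t_k}$, they converge to $L$ with respect to $\dd$ by \eqref{est:d-flow}. Lemma \ref{lem:conv}(b) proves the claim.

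The M\"obius transformations generated by \eqref{eq:fields} act on $\ell\cup\{\infty\}$ as $PSL_2(\R)$. So there is one such transformation $N$, at distance $O(\theta)$ from the identity, which maps $p_i+v(p_i)\nu(p_i)$ to $p_i$ for $i=0,1,2$. Then $N(M(t))=L_w$ with $w\in\YY$ and $\norm w_{C^1}\lesssim\theta$. We fix $\theta$ so small that \eqref{est:local} applies to $w$. As $L\cap\ell$ is finite, we can also require that a transformation in this neighbourhood of the identity which maps all the $p_i$ into $L$ is the identity.

Now
$$W(M)-W_g=\int_0^t\de^2+\WW(w)-W_g\gtrsim\int_0^t\de^2+\norm w_{H^2}^2,$$
which proves the first assertion. If $G=0$, then $M(t)=M$, and $w=0$ by \eqref{est:local}. Thus $N(M)=L$, so $N$ is the identity.

Finally, let $W(M_k)\to W_g$. Then $\dd(M_k,M_k(t_k))\to0$ by \eqref{est:d-flow}, and $\dd(L_{w_k},L)\to0$. Along any subsequence with $N_k\to N$ we get $\dd(M_k,N^{-1}(L))\to0$. Lemma \ref{lem:conv}(a) gives $N(p_i)\in L$, so $N$ is again the identity.
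\end{proof}

\section{$L^2$-\L ojasiewicz estimates near spheres with small handles}\label{sec:loj}

Let $S=\partial B_1(-e_3)$, a unit sphere through the origin. For $a,b\in\R$ and $\la>0$ we consider the equivariant M\"obius transformation
$$\Phi(y)=be_3+\la\,\frac{y-ae_3}{\rho(y)^2},\qquad\rho(y):=|y-ae_3|.$$
Its conformal factor is $\la/\rho^2$.

\begin{defn}\label{def:U}
Let $\UU(\eta)$ be the set of equivariant embeddings $f:L\to\R^3$ of the form $f=\Phi\circ\tilde f$, where $\tilde f:L\to\R^3$ is an embedding which fixes $p_0,p_1,p_2$, and where $\Si=f(L)$ and $\tSi=\tilde f(L)$ satisfy $ae_3\notin\overline{\Omega_{\tSi}}$ and
$$|a|+|b|+\la+\dd(\tSi,L)+\dd(\Si,S)<\eta,\qquad W(\Si)<W_g+\eta .$$
\end{defn}

The first condition means that $\Omega_\Si=\Phi(\Omega_{\tSi})$. The parameters $a,b,\la$ are determined by the three points $\Phi(p_i)=f(p_i)\in\ell$, and the maps $s\mapsto b+\la/(s-a)$ form an open subset of $PGL_2(\R)$. Hence the parameters depend continuously on $f$, and $\UU(\eta)$ is $C^2$-open among equivariant embeddings.

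We always take $\eta\le\eta_0$, where $\eta_0<\min(1,\eta_*,8\pi-W_g)$ is a small constant. We require in particular that $0$ is the only point of $L\cap\ell$ in $B_{2\eta_0}$. By Gauss--Bonnet, $\int|A|^2=4W+8\pi(g-1)$ in genus $g$, so $\tSi$ satisfies \eqref{ass:well}.

By Lemma \ref{lem:conv}(a), we may also assume that $\Si$ and $\tSi$ are close to $S$ and $L$ in the Hausdorff distance. The formula $|\Phi(y)-\Phi(z)|=\la|y-z|/(\rho(y)\rho(z))$ shows that the diameter of $\Si$ is comparable to $\la/\min_{\tSi}\rho$. Therefore
\begin{equation}\label{est:rho-min}
\min_{\tSi}\rho\sim\la .
\end{equation}
The M\"obius invariance of $W$ implies that $G_\Si\circ\Phi=(\rho^2/\la)^3G_{\tSi}$, and so
\begin{equation}\label{eq:delta}
\de^2:=\de(\Si)^2=\la^{-4}\int_{\tSi}\rho^8G^2 .
\end{equation}

The main estimate of this section is the following.

\begin{thm}\label{thm:loj}
If $\eta_0$ is sufficiently small, then every $f\in\UU(\eta_0)$ satisfies
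\begin{equation}\label{est:loj}
0\le W(\Si)-W_g\lesssim\norm G_{L^2(\Si)}^2 .
\end{equation}
\end{thm}

We deduce it from a more precise statement involving the weighted norms
$$\norm w_{(j)}^2:=\int_Lr^j\,[w]_2^2,\qquad j\in\{-1,0,1\}.$$

\begin{prop}\label{prop:w}
For every sufficiently small $\theta>0$ there is $\eta>0$ such that the following holds. If $f\in\UU(\eta)$ and $\de\le1$, then $\tSi=L_w$ for some $w\in\YY$ with
\begin{equation}\label{est:graph}
[w]_1+r|\na^2w|\le\theta
\end{equation}
and
\begin{equation}\label{est:w}
\norm w_{(0)}\lesssim\de,\qquad\norm w_{(1)}\lesssim\la^{1/2}\de .
\end{equation}
\end{prop}

For the proof we need two Hardy inequalities. The first,
\begin{equation}\label{est:hardy1}
\int_Lr^{-1}u^2\lesssim\int_Lr\,(u^2+|\na u|^2),
\end{equation}
holds for all Lipschitz $u$. It follows by cutting off and integrating by parts along rays from the origin.

For the second, let $\XX$ be the space of even $C^2$ functions on $L$ which vanish at the origin. In the coordinates $y'$, the gradient of $\phi\in\XX$ is odd under $y'\mapsto-y'$, so it has mean zero on each circle about $0$. Wirtinger's inequality on these circles, followed by Hardy's inequality along rays, gives
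\begin{equation}\label{est:hardy2}
\int_Lr^{-j}\big(r^{-4}\phi^2+r^{-2}|\na\phi|^2\big)\lesssim\norm\phi_{(-j)}^2\qquad\text{for }\phi\in\XX,\ j\in\{0,1\}.
\end{equation}

\begin{lemma}\label{lem:linear}
For $w\in\YY$ and $j\in\{0,1\}$ we have
$$\norm w_{(j)}\lesssim m_j(w):=\sup\{|Q(w,\phi)|:\ \phi\in\XX,\ \norm\phi_{(-j)}\le1\}.$$
\end{lemma}

\begin{proof}
The function $\nu_3$ is even, lies in $\ker Q$, and equals $1$ at the origin. Replacing $\phi$ by $\phi-\phi(0)\nu_3$, we see that
\begin{equation}\label{est:all-phi}
|Q(w,\phi)|\lesssim m_j(w)\norm\phi_{(-j)}\qquad\text{for every even }\phi\in C^2(L).
\end{equation}

Let $P=1-\Delta$. We next check that
\begin{equation}\label{est:CZ}
\norm u_{(i)}\lesssim\norm{r^{i/2}Pu}_{L^2}\qquad\text{for }u\in C^2(L),\ i\in\{-1,0,1\}.
\end{equation}
By Stein \cite{Stein}, the Riesz transforms are bounded on $L^2(\R^2,|z|^i\,dz)$ for $|i|<2$. We apply this in isothermal coordinates about the origin and use interior estimates elsewhere. This gives \eqref{est:CZ} with the additional term $\norm{r^{i/2}[u]_1}_{L^2}$ on the right. For $i\le0$, \eqref{est:hardy1} bounds this term by a multiple of $\norm u_{H^2}\lesssim\norm{Pu}_{L^2}$. For $i=1$ we use
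$$\norm u_{H^1}\lesssim\norm u_{W^{2,5/4}}\lesssim\norm{Pu}_{L^{5/4}}\lesssim\norm{r^{1/2}Pu}_{L^2},$$
where the last step holds because $r^{-1/2}\in L^{10/3}$. This proves \eqref{est:CZ}.

The linearisation of $G$ differs from $\frac12\Delta^2$ by an operator of order two. Hence
$$Q(w,\phi)=\frac12\int_LPw\,P\phi+\int_Lw\,\mathcal R\phi$$
for a second order operator $\mathcal R$ with smooth coefficients. We take $\phi=P^{-1}(r^jPw)$. This is an even $C^2$ function, and $\norm\phi_{(-j)}\lesssim\norm{r^{j/2}Pw}_{L^2}$ by \eqref{est:CZ}. From \eqref{est:all-phi} and \eqref{est:CZ} we obtain
\begin{equation}\label{est:garding}
\norm w_{(j)}\lesssim\norm{r^{j/2}Pw}_{L^2}\lesssim m_j(w)+\norm w_{C^0}.
\end{equation}

Suppose the lemma fails. Then there are $w_k\in\YY$ with $\norm{w_k}_{(j)}=1$ and $m_j(w_k)\to0$. They are bounded in $W^{2,5/4}$, so a subsequence converges uniformly. The limit is even and vanishes at the $p_i$. By \eqref{est:all-phi} and averaging of test functions it solves the linearised equation in the sense of distributions, so it lies in $\ker Q$. By \eqref{eq:Y} it is zero, which contradicts \eqref{est:garding}.
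\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:w}]
\textbf{Proof of \eqref{est:graph}.}
It is enough to consider a sequence $f_k\in\UU(\eta_k)$ with $\eta_k\to0$ and $\de_k\le1$, and to prove the assertion for large $k$. We omit the index.

Fix a small $s>0$. By Lemma \ref{lem:conv}(c), we eventually have $\norm A_{L^2(\tSi\cap B_s(y))}\lesssim s$ for all $y$. For $y\in\tSi$, let $R=\min(s,\rho(y)/2)$. By \eqref{eq:delta} and \eqref{est:rho-min},
$$\norm G_{L^2(\tSi\cap B_R(y))}\lesssim\la^2\rho(y)^{-4}\lesssim R^{-2}.$$
Proposition \ref{prop:KS}(i) therefore gives
\begin{equation}\label{est:A}
|A(y)|\lesssim\sqrt s\,\big(s^{-1}+\rho(y)^{-1}\big)\qquad\text{on }\tSi .
\end{equation}
Since $a\to0$, Lemma \ref{lem:conv}(b) shows that, outside any fixed ball about the origin, $\tSi$ is a single graph which converges to $L$ in $C^2$.

Near the origin we use the symmetry. We have $\tilde f(0)=0$, and $d\tilde f(0)$ commutes with the rotation by $\pi$ about $\ell$. So the tangent plane of $\tSi$ at $0$ is horizontal. Let $R_1\le2s$ be the largest radius such that $\tSi$ contains the graph of a function $v$ on $\{|y'|<R_1\}$ with $v(0)=0$ and $|\na v|\le1$. This function is unique because $\tSi$ is embedded, and hence it is even.

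Since $\rho\ge|y'|$, \eqref{est:A} gives $|y'||\na^2v|\lesssim\sqrt s$. We integrate along a half circle from $y'$ to $-y'$ and use $\na v(-y')=-\na v(y')$. This gives
$$|\na v|+|y'||\na^2v|\lesssim\sqrt s .$$
For small $s$ we thus have $|\na v|\le\frac12$. As $\tSi$ is smooth and closed, the graph can be continued unless $R_1=2s$. So $R_1=2s$.

Over $L\cap B_{3s/2}$, this piece of $\tSi$ is the normal graph of a function $w$ with $[w]_1+r|\na^2w|\lesssim\sqrt s$. It agrees on the overlap with the single graph found outside $B_{s/2}$. The two pieces form a closed surface, which is all of $\tSi$ by connectedness. Choosing $s$ small in terms of $\theta$, we get \eqref{est:graph}. Finally, $w\in\YY$ because $\tSi$ is symmetric and contains the $p_i$.

\smallskip
\textbf{Proof of \eqref{est:w}.}
As $w(0)=0$, we have $|w|\lesssim\theta r$. For $y\in L$ and $\tau\in[0,1]$, the point $z=y+\tau w(y)\nu(y)$ thus satisfies $|z|\sim r(y)$, and also $|z_3|\le\frac12|z'|$ if $y$ is near the origin. Hence $\rho(z)\sim|a|+r(y)$. Comparing with \eqref{est:rho-min}, we find
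\begin{equation}\label{est:rho}
|a|\sim\la,\qquad\rho\big(y+\tau w(y)\nu(y)\big)\sim\la+r(y)\quad\text{for }\tau\in[0,1].
\end{equation}

Let $\phi\in\XX$. At $x=\Phi(z)$, where $z=y+w(y)\nu(y)$, the variation $t\mapsto\Phi(L_{w+t\phi})$ of $\Si$ has normal velocity
\begin{equation}\label{def:V}
V_\phi(x)=\frac\la{\rho(z)^2}\,\phi(y)\,\langle\nu_L(y),\nu_{\tSi}(z)\rangle .
\end{equation}
By M\"obius invariance,
\begin{equation}\label{eq:transfer}
d\WW(w)\phi=\int_\Si G\,V_\phi .
\end{equation}
For $j\in\{0,1\}$, \eqref{est:rho} and \eqref{est:hardy2} give
$$\norm{V_\phi}_{L^2(\Si)}^2\lesssim\int_L\frac{\la^4\phi^2}{(\la+r)^8}\le\la^j\int_Lr^{-4-j}\phi^2\lesssim\la^j\norm\phi_{(-j)}^2 .$$
Hence $|d\WW(w)\phi|\lesssim\la^{j/2}\de\norm\phi_{(-j)}$. On the other hand, \eqref{est:taylor}, \eqref{est:graph} and \eqref{est:hardy2} give
$$|d\WW(w)\phi-Q(w,\phi)|\lesssim\theta\int_L[w]_2\big([\phi]_2+r^{-1}[\phi]_1\big)\lesssim\theta\norm w_{(j)}\norm\phi_{(-j)} .$$
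Lemma \ref{lem:linear} now yields $\norm w_{(j)}\lesssim\la^{j/2}\de+\theta\norm w_{(j)}$. For small $\theta$ the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loj}]
The lower bound follows from Lemma \ref{lem:well}. The upper bound is trivial if $\de>1$. If $\de\le1$, it follows from \eqref{est:local} and the first estimate in \eqref{est:w}.
\end{proof}

We now keep $\eta_0$ fixed. The next lemma will prevent the flow from leaving $\UU(\eta_0)$.

\begin{lemma}\label{lem:improve}
For every $\eta>0$ there is $\beta>0$ such that each $f\in\UU(\eta_0)$ with $W(\Si)\le W_g+\beta$ and $\dd(\Si,S)\le\beta$ belongs to $\UU(\eta)$.
\end{lemma}

\begin{proof}
Let $f_k\in\UU(\eta_0)$ satisfy $W(\Si_k)\to W_g$ and $\dd(\Si_k,S)\to0$. Then $\dd(\tSi_k,L)\to0$ by Lemma \ref{lem:well}. Both $\Si_k$ and $\tSi_k$ converge in the Hausdorff distance. Let $(a,b,\la)$ be a subsequential limit of the parameters. We have to show that it is zero.

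If $\la>0$, then by \eqref{est:rho-min} we can pass to the limit and get $\Phi(L)=S$, which is impossible as $g\ge1$. So $\la=0$. Then \eqref{est:rho-min} gives $ae_3\in L$, and hence $a=0$. Finally, $f_k(p_1)=\Phi_k(p_1)\to be_3$. Thus $be_3\in S$, and $b=0$ because $|b|<2$.
\end{proof}

\section{An almost conserved quantity and proof of the main theorem}\label{sec:main}

Recall the definitions of $I$ and $\psi$ from \eqref{def:I}. Approximating $\psi$ by uniformly bounded continuous functions, we see that an embedded Willmore flow satisfies
\begin{equation}\label{eq:I-flow}
I(\Si_t)-I(\Si_0)=-\int_0^t\int_{\Si_\tau}\psi\,G\,d\mu\,d\tau .
\end{equation}

\begin{prop}\label{prop:I}
There is a constant $C$ such that for every $\alpha>0$ there exists $\eta>0$ for which all $f\in\UU(\eta)$ satisfy
\begin{equation}\label{est:conserved}
\Big|\int_\Si\psi\,G\Big|\le\alpha\de+C\de^2
\end{equation}
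and
\begin{equation}\label{est:sign}
I(\Si)\ge-C\de .
\end{equation}
\end{prop}

\begin{proof}
We have $|\psi|\le1$, and the area and the enclosed volume of $\Si$ are bounded. So both estimates are trivial if $\de>1$. We may thus assume that the conclusions of Proposition \ref{prop:w} hold, with $\theta$ as small as we like.

\smallskip
\textbf{Proof of \eqref{est:conserved}.}
By \eqref{eq:h}, the last two fields in \eqref{eq:fields} have normal components
$$y\cdot\nu=-\tfrac12(\kappa_1y_1^2+\kappa_2y_2^2)+O(r^4),\qquad K\cdot\nu=-(y_1^2+y_2^2)+O(r^4).$$
Since $\kappa_1\ne\kappa_2$, a linear combination of these gives a function
$$\zeta\in\XX\cap\ker Q\qquad\text{with}\qquad\zeta=y_1^2-y_2^2+O(r^4).$$
We have $Q(w,\zeta)=0$ and $[\zeta]_1\lesssim r$. Hence \eqref{est:taylor}, \eqref{est:hardy1} and \eqref{est:w} yield
$$|d\WW(w)\zeta|\lesssim\int_L[w]_1[w]_2+r[w]_2^2\lesssim\int_Lr^{-1}[w]_1^2+r[w]_2^2\lesssim\norm w_{(1)}^2\lesssim\la\de^2 .$$
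By \eqref{eq:transfer}, this means that
\begin{equation}\label{est:zeta}
\Big|\int_\Si G\,\la^{-1}V_\zeta\Big|\lesssim\de^2 .
\end{equation}

It remains to compare $\la^{-1}V_\zeta$ with $\psi$. Let $x,y,z$ be related as in \eqref{def:V}. As $\psi$ is homogeneous of degree zero,
$$\psi(x-be_3)=\psi(z-ae_3)=\frac{z_1^2-z_2^2}{\rho(z)^2}.$$
We know that $|z-y|\lesssim\theta r$, that $\langle\nu_L,\nu_{\tSi}\rangle=1+O(\theta)$, and that $\rho(z)\gtrsim r$. Therefore
$$|\la^{-1}V_\zeta(x)-\psi(x-be_3)|\lesssim\theta+r(y).$$
Moreover, by \eqref{est:rho},
$$\int_\Si r(y)^2\,d\mu(x)\lesssim\int_L\frac{\la^2r^2}{(\la+r)^4}\lesssim\la .$$
Finally, $|\psi(x-be_3)-\psi(x)|\lesssim|b|^{1/2}$ for $|x|\ge|b|^{1/2}$, and the rest of $\Si$ has area $O(|b|)$ by \eqref{est:area}. Altogether,
$$\norm{\la^{-1}V_\zeta-\psi}_{L^2(\Si)}\lesssim\theta+\eta^{1/2}.$$
Together with \eqref{est:zeta}, this gives \eqref{est:conserved} once $\theta$ and $\eta$ are small.

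\smallskip
\textbf{Proof of \eqref{est:sign}.}
By \eqref{est:rho}, none of the surfaces $L_{\tau w}$ with $\tau\in[0,1]$ passes through $ae_3$. So $ae_3$ lies outside $L$, and $\Phi(L)$ encloses $\Phi(\Omega_L)$. The regions $\Omega_L$ and $\Omega_{\tSi}$ differ only within the set swept out by these surfaces. Using \eqref{est:rho}, \eqref{est:hardy2} and \eqref{est:w}, we obtain
$$|I(\Si)-I(\Phi(L))|\lesssim\int_L\frac{\la^3|w|}{(\la+r)^6}\le\Big(\int_L\frac{w^2}{r^4}\Big)^{1/2}\Big(\int_L\frac{\la^6r^4}{(\la+r)^{12}}\Big)^{1/2}\lesssim\de .$$

It is thus enough to show that $I(\Phi(L))\ge0$. Let $\bar y=(y_2,y_1,y_3)$. The reflection $y\mapsto\bar y$ commutes with $\Phi$ and changes the sign of $\psi$. Hence
\begin{equation}\label{eq:swap}
2I(\Phi(L))=\int_{\R^3}\psi(\Phi(y))\,\big(\mathbf 1_{\Omega_L}(y)-\mathbf 1_{\Omega_L}(\bar y)\big)\,\frac{\la^3}{\rho^6}\,dy .
\end{equation}
Since $h$ is analytic in $y_1^2$ and $y_2^2$,
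$$h(y')-h(\bar y')=(y_1^2-y_2^2)\Big(\frac{\kappa_1-\kappa_2}2+O(|y'|^2)\Big).$$
Near the origin this has the same sign as $\psi\circ\Phi$. So the integrand in \eqref{eq:swap} is nonnegative on a fixed ball about the origin. The complement of this ball contributes $O(\la^3)$.

Within the ball, consider the set
$$\{\la\le|y'|\le2\la,\ \ 2|y_2|\le|y_1|,\ \ h(\bar y')<y_3<h(y')\}.$$
Its volume is comparable to $\la^4$. On it we have $\rho\sim\la$, so $x=\Phi(y)$ satisfies $x_1^2-x_2^2\gtrsim1$ and $|x|\lesssim1$. This set therefore contributes at least $c\la$ for some $c>0$. Hence $I(\Phi(L))>0$ if $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We will choose small constants $\alpha$, then $\eta\le\eta_0/2$ as in Proposition \ref{prop:I}, and then $s$. The constants $c_i,C_i$ below depend on none of them.

\smallskip
\textbf{The initial surface.}
Fix a symmetric function $0\le\chi\in C_c^\infty(\R^3\setminus\ell)$ with $2c_1:=\int_S\chi\psi^2>0$, and let
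$$F_s(x)=x-s\,\chi(x)\psi(x)\,(x+e_3).$$
For small $s>0$ this is an equivariant diffeomorphism of $\R^3$. The sphere $S$ is a critical point of $W$, its normal is $x+e_3$, and $I(S)=0$. Therefore
$$W(F_s(S))=4\pi+O(s^2),\qquad\dd(F_s(S),S)=O(s),\qquad I(F_s(S))=-2c_1s+O(s^2).$$

Let $\Phi_\la$ be the M\"obius transformation with $a=\la/2$ and $b=0$, and set $f_0=F_s\circ\Phi_\la|_L$. As $\la\to0$, the surfaces $\Phi_\la(L)=\iota(\la^{-1}L-\frac12e_3)$ converge smoothly away from the origin to $\iota(\{y_3=-\frac12\})=S\setminus\{0\}$. Their area near the origin is controlled by \eqref{est:area}. Since $F_s$ is the identity near the origin, $W(\Si_0)-W_g$ converges to $W(F_s(S))-4\pi$. So for each small $s$ and all sufficiently small $\la$,
\begin{equation}\label{est:data}
W(\Si_0)-W_g\le C_1s^2,\qquad\dd(\Si_0,S)\le C_1s,\qquad I(\Si_0)\le-c_1s .
\end{equation}

The map $\Phi_\la^{-1}\circ F_s\circ\Phi_\la$ is a diffeomorphism of $\R^3$. It is the identity near $\ell$ and outside a ball of radius $O(\la)$. Also, $ae_3$ lies outside $L$. It follows that $f_0\in\UU(\eta)$ if $s$ and $\la$ are small.

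\smallskip
\textbf{The flow stays in $\UU(\eta)$.}
Let $f_t$, $t\in[0,T)$, be the maximal solution. It consists of equivariant embeddings. Let $[0,T_1)$ be the maximal interval on which $f_t\in\UU(\eta_0)$.

On this interval, $E(t):=W(\Si_t)-W_g$ satisfies $E'=-\de^2$ and $0\le E\lesssim\de^2$ by Theorem \ref{thm:loj}. Thus $\de\lesssim-(\sqrt E)'$ as long as $E>0$, and $\de=0$ afterwards. With \eqref{est:data}, we get
\begin{equation}\label{est:length}
\int_0^{T_1}\de^2\le C_1s^2,\qquad\int_0^{T_1}\de\le C_2s .
\end{equation}
By \eqref{est:d-flow} we have $\dd(\Si_t,S)\le C_3s$. For small $s$, Lemma \ref{lem:improve} shows that $f_t\in\UU(\eta)$ for all $t<T_1$.

Suppose that $T_1<T$. The parameters $a,b,\la$ converge along a sequence of times increasing to $T_1$. The limit of $\la$ is positive, since otherwise $f_{T_1}(p_1)=f_{T_1}(p_2)$. The surfaces $\tSi_t$ stay bounded and, by \eqref{est:rho-min}, stay away from $ae_3$. So the decomposition in Definition \ref{def:U} passes to the limit, and $f_{T_1}\in\UU(\eta_0)$. As this set is open, we have a contradiction. Hence $T_1=T$.

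If $\eta$ is small in terms of $\eps$, this gives the energy bound and, by Lemma \ref{lem:conv}(a), the bound on the Hausdorff distance.

\smallskip
\textbf{The existence time is finite.}
By \eqref{eq:I-flow}, \eqref{est:conserved}, \eqref{est:data} and \eqref{est:length},
$$I(\Si_t)\le-c_1s+\alpha C_2s+CC_1s^2\qquad\text{for all }t<T.$$
We take $\alpha=c_1/(4C_2)$. For small $s$ we then have $I(\Si_t)\le-c_1s/2$. Now \eqref{est:sign} gives $\de(\Si_t)\ge c_2s$ for all $t<T$, with $c_2=c_1/(2C)$. By \eqref{est:length},
$$T\le C_1c_2^{-2}<\infty .$$

\smallskip
\textbf{The blow-up.}
Let $a,b,\la$ now denote the parameters of $f_t$, and set
$$\hSi_t:=\la^{-1}(\Si_t-be_3)=\iota(\tSi_t-ae_3).$$
These surfaces avoid a fixed ball about the origin, and $\iota$ is Lipschitz outside this ball. The transformation law of the principal curvatures under inversion gives $|A_{\hSi}|^2d\mu_{\hSi}\lesssim|A_{\tSi}|^2d\mu_{\tSi}+|x|^{-2}d\mu_{\hSi}$. By \eqref{est:area} and Lemma \ref{lem:conv}(c), there is thus a fixed radius $R>0$ such that
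\begin{equation}\label{est:nonconc}
\sup_x\int_{\hSi_t\cap B_R(x)}|A|^2\le\eps_0\qquad\text{for all }t<T,
\end{equation}
provided $\eta$ was chosen small enough. Proposition \ref{prop:KS}(ii), applied to $\Si_t$, gives $\la(t)^4\lesssim T-t$.

Since $\int_0^T\de^2<\infty$, there are times $t_k\nearrow T$ with $(T-t_k)\de(\Si_{t_k})^2\to0$. Then
$$\de(\hSi_{t_k})=\la(t_k)^2\,\de(\Si_{t_k})\to0 .$$
By \eqref{est:nonconc} and Proposition \ref{prop:KS}(i), the surfaces $\hSi_{t_k}$ have uniformly bounded curvature. Their area is locally bounded by \eqref{est:area}. As in the proof of Lemma \ref{lem:conv}(b), a subsequence converges in $C^2_{loc}$, sheet by sheet, to a properly immersed surface $\hSi$. This surface satisfies $G=0$ weakly, so it is smooth.

We may also assume that $a(t_k)\to a_\infty$, and that $\tSi_{t_k}$ converges as a varifold and in the Hausdorff distance. By \eqref{est:rho-min}, the Hausdorff limit is
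$$M=a_\infty e_3+\big(\iota(\hSi)\cup\{0\}\big).$$
This set is connected and contains the $p_i$, so $\hSi$ is nonempty and has no compact component. The limit varifold has energy below $8\pi$, so its density is less than $2$ everywhere. Hence $\hSi$ is embedded and has multiplicity one. Its density at infinity equals the density of the limit varifold at $a_\infty e_3$, and so is also less than $2$.

Proposition \ref{prop:KS}(iii) now shows that $M$ is a smooth closed surface with $G=0$. It is symmetric, and by lower semicontinuity it satisfies \eqref{ass:well}. Lemma \ref{lem:well} gives $M=L$, and therefore $a_\infty=0$. We conclude that $\hSi=\iota(L\setminus\{0\})$. This is the image of $\xi_{g,1}$ under a M\"obius transformation which sends one of its points to infinity, as claimed.
\end{proof}

\end{document}
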